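\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{result}{Main Result}
\newcommand{\tww}{\operatorname{tww}}
\newcommand{\otww}{\operatorname{otww}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\bigoh}{\mathcal{O}}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}\quad}

\title{Approximating Twin-Width\\ up to the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Most algorithms based on twin-width need a contraction sequence, and the known methods for finding one apply only to restricted inputs. We ask how small a width can be guaranteed on an arbitrary $n$-vertex graph of bounded twin-width.

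Our first result is a polynomial-time algorithm that achieves width $\bigoh(\sqrt n\log n)$ on such graphs. On all graphs, it approximates twin-width within $\bigoh(n^{2/3})$ and oriented twin-width within $\bigoh(\sqrt n)$. Our second result is a matching lower bound in the low-degree model. For every $\varepsilon>0$ we construct two distributions of bounded-degree graphs, one of constant twin-width and one of twin-width at least $n^{1/2-\varepsilon}$ with high probability, that agree on all moments of order up to $n^{\Omega(1)}$. Unless a polynomial-time algorithm tells these distributions apart, no fixed-parameter or \textsf{XP} approximation of twin-width exists, even if it may lose an additional factor of $n^{1/2-\varepsilon}$.
\end{abstract}

\section{Introduction}

\emph{Twin-width} measures how well a graph can be folded onto a single vertex~\cite{tww1}. A \emph{contraction sequence} starts with the partition into singletons and repeatedly merges two parts. Its width is the largest number of parts to which a single part is ever partially adjacent. Proper minor-closed classes and classes of bounded rank-width admit sequences of bounded width, and such a sequence allows first-order properties to be decided in linear time.

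Finding a good sequence is much harder than using one. It is \textsf{NP}-complete to recognize twin-width at most $4$~\cite{BBD}. Ganian and Rocton~\cite{GR} single out, as the main open question on the parameter, whether a fixed-parameter algorithm can output a sequence of width $f(d)$ on every graph of twin-width $d$. Such algorithms are known for ordered graphs~\cite{tww4}, and when the running time may depend on the feedback edge number~\cite{BGR1}, the vertex integrity~\cite{BGR2} or the treedepth~\cite{GR}.

On unrestricted inputs one may ask for less, and let the width grow with the number $n$ of vertices. This has recently paid off for a related decomposition. Merge sequences of width $n^{o(1)}$ can be computed on every class of bounded twin-width~\cite{DMPT}, and they suffice for first-order model checking~\cite{DMT}. It is natural to hope for the same for contraction sequences, which leads to the question studied here: \emph{given an $n$-vertex graph of constant twin-width, how small a width can we reach efficiently?}

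\head{Results.}
We show that the exponent $1/2$ can be reached, and that low-degree methods cannot improve on it. We begin with the algorithms.

\begin{result}\label{res:one}
For an $n$-vertex graph of twin-width $d\ge1$, one can compute in polynomial time contraction sequences of width $2^{\bigoh(d)}\sqrt n\log n$, of width $\bigoh(d^{1/3}n^{2/3})$, and of oriented width $\bigoh(\sqrt{dn})$.
\end{result}

Main Result~\ref{res:one} (formalized in Theorem~\ref{thm:one}) gives, to our knowledge, the first approximation of twin-width with ratio $n^{1-\Omega(1)}$ on all graphs. The bound of roughly $\sqrt n$ for constant $d$ may look weak. Our main contribution explains it.

\begin{result}\label{res:two}
For every $\varepsilon>0$ there are $d,\delta>0$ such that, for infinitely many $n$, there are two distributions of $n$-vertex graphs with the following properties. With probability $1-o(1)$, the first has twin-width at most $d$ and the second has twin-width at least $n^{1/2-\varepsilon}$. Yet every polynomial of degree at most $n^\delta$ in the entries of the adjacency matrix has the same expectation under both.
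\end{result}

Main Result~\ref{res:two} (formalized in Theorem~\ref{thm:two}) is unconditional. It shows, for instance, that the mean and variance of every small subgraph count, and of the trace of every small power of the adjacency matrix, are the same in the two cases. Bounds of this kind are the standard evidence for average-case hardness~\cite{Hopkins,KWB}, where polynomials of logarithmic degree already serve as a proxy for polynomial time. If the usual prediction holds for our distributions, then the question of Ganian and Rocton has a negative answer in a very strong form: even an \textsf{XP} algorithm cannot guarantee width $f(d)\cdot n^{1/2-\varepsilon}$ (Corollary~\ref{cor:hard}). The exponent in Main Result~\ref{res:one} is then optimal for bounded $d$, and so is the exponent of the ratio for oriented twin-width.

Two limitations should be stated. First, we do not prove \textsf{NP}-hardness. The step from low-degree tests to all efficient algorithms is a hypothesis, and general conjectures of this type have counterexamples~\cite{HW,BHJK}. Second, when $d$ is unbounded, our results leave the best ratio for ordinary twin-width between $n^{1/2}$ and $n^{2/3}$.

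\head{Technical Contributions.}
The algorithms cut the graph into groups that few vertices tell apart, and contract one group at a time. For small $d$ the groups are intervals of a low-crossing order in the sense of Welzl~\cite{Welzl}. For general $d$ we eliminate near-twins, as in the work on symmetric-difference degeneracy~\cite{BDSZ,BGKM}, and retire a group before it takes part in too many errors.

For the lower bound, both distributions consist of lifts of one small base graph. Each base vertex is replaced by $N$ vertices, and each base edge by a perfect matching. If the matchings are uniformly random, the twin-width is nearly $\sqrt N$. In the planted distribution, each set of $N$ vertices carries a hidden order, and each matching shuffles one order into the next. The shuffle has to be simple enough to keep the twin-width constant, yet the composition of $\bigoh(\log N)$ shuffles has to be almost uniform. It must also be symmetric, because a path can traverse an edge in either direction.

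We obtain such a shuffle by placing $N$ cards at random vertices of an ordered expander, moving each card by one step, and recording the change in their relative order. The use of random positions is borrowed from the geometric model of the riffle shuffle~\cite{BD}. An eigenvalue comparison then shows that the entire deck mixes in logarithmically many steps. The second ingredient is a base graph of bounded twin-width whose small subgraphs consist mostly of long paths, a property familiar from integrality gaps on random graphs~\cite{ABLT}. Along each such path the hidden orders are forgotten. Finally, we pass from nearly equal to equal moments by a correction in the style of Alon, Goldreich and Mansour~\cite{AGM}.

\head{Related Work.}
Ahn, Hendrey, Kim and Oum~\cite{AHKO} bound the twin-width of $m$-edge graphs by $\bigoh(\sqrt m)$, also by contracting groups one at a time. Biedl, LaGrange and Spirkl~\cite{BLS} study upper bounds for graphs of bounded VC-dimension. Expanders of bounded twin-width were first built, from iterated lifts, in~\cite{tww2}. That paper also shows by counting that almost all cubic graphs have unbounded twin-width, and the exponent for random regular graphs was determined in~\cite{HNST}. Our Lemma~\ref{lem:null} is a counting argument of the same kind.

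Kunisky and Yu~\cite{KY} study the detection of noisy lifts of a fixed graph, and Alon and Nussboim~\cite{AN} study which properties of random graphs survive under limited independence. On the worst-case side, Bonnet~\cite{Bonnet} recently excluded constant-factor approximations for treewidth, clique-width and several other parameters, though not for twin-width. Twin-width on graphs of bounded treedepth is revisited in~\cite{DGGGW}.

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$ and $S_N$ for the group of permutations of $[N]$. Logarithms are binary.

The \emph{cycle rank} $\beta(F)$ of an edge set $F$ is the number of its edges outside a spanning forest. We call $F$ \emph{leafless} if no vertex has degree exactly $1$ in $F$. A leafless set decomposes into \emph{threads}, that is, maximal paths (possibly closed) whose internal vertices have degree $2$ in $F$. A component that is a cycle counts as one thread with an arbitrary end. Counting degrees shows that $F$ has at most $3\beta(F)$ threads, which together have at most $2\beta(F)$ distinct ends.

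\head{Twin-Width.}
Two disjoint vertex sets are \emph{homogeneous} if all or none of the possible edges between them are present. A \emph{contraction sequence} of $G$ is a sequence of partitions of $V(G)$ that starts with singletons, merges two parts in each step, and ends with one part. The \emph{red degree} of a part is the number of other parts not homogeneous to it. The \emph{width} of the sequence is the largest red degree that occurs, and $\tww(G)$ is the minimum width.

\begin{fact}[\cite{BFLP}]\label{fact:traces}
If $\tww(G)\le d$ and $\emptyset\ne X\subseteq V(G)$, then at most $(d+2)2^{d+1}|X|$ subsets of $X$ have the form $N(v)\cap X$.
\end{fact}

\head{Oriented Twin-Width.}
A vertex $z\notin X$ \emph{splits} $X$ if it has both a neighbor and a non-neighbor in $X$. The \emph{out-degree} of a part $X$ is the number of parts containing a vertex that splits $X$. Replacing red degree by out-degree defines the \emph{oriented width} of a sequence and the parameter $\otww(G)$~\cite{tww6}. We have $\otww(G)\le\tww(G)$, and neither parameter increases when vertices are deleted.

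\head{Grid Minors.}
A \emph{$t$-grid minor} of a matrix is a division of its rows into $t$ intervals and of its columns into $t$ intervals, called \emph{strips}, such that each of the $t^2$ cells has a non-zero entry. A matrix without one is \emph{$t$-grid-free}. This property survives transposing, taking submatrices, setting entries to zero, and increasing $t$.

\begin{fact}[\cite{tww1}]\label{fact:grid}
There is a function $h$ such that $\tww(G)\le h(t)$ whenever the adjacency matrix of $G$ is $t$-grid-free in some vertex order.
\end{fact}

\begin{fact}[\cite{MT}]\label{fact:MT}
For every $t$ there is an integer $c_t$ such that every $m\times m$ matrix with at least $c_tm$ non-zero entries has a $t$-grid minor.
\end{fact}

It follows that a sum of $k$ matrices that are $t$-grid-free is $kc_t$-grid-free. Indeed, in a grid minor of order $m=kc_t$, some summand would be non-zero in at least $c_tm$ cells. Fact~\ref{fact:MT}, applied to the $m\times m$ matrix of cells, would give a $t$-grid minor of that summand.

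\head{Expanders.}
We use the Margulis--Gabber--Galil construction.

\begin{fact}[\cite{GG}, see {\cite[Section 8]{HLW}}]\label{fact:GG}
Consider the eight bijections of $\mathbb Z_m^2$ that send $(x,y)$ to $(x\pm2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm2x)$ and $(x,y\pm(2x+1))$. The average of their permutation matrices is symmetric, and its second largest eigenvalue is at most $5\sqrt2/8$.
\end{fact}

\head{Lifts and Tests.}
Let $B$ be a simple graph whose edges are oriented arbitrarily. An \emph{$N$-lift} of $B$ is specified by a permutation $\pi_e\in S_N$ for every edge $e=uv$. It has vertex set $V(B)\times[N]$ and the edges $(u,i)(v,\pi_e(i))$. The sets $\{v\}\times[N]$ are its \emph{fibers}.

A \emph{test of degree $D$} is a sum of real-valued functions of the lift, each of which depends on at most $D$ of the permutations. Every polynomial of degree at most $D$ in the entries of the adjacency matrix is such a test.

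\section{Grid Minors in Expanders and Lifts}

This section provides two constructions that avoid large grid minors. Both rest on one observation.

Given a grid minor, choose a non-zero entry in each cell and call these entries \emph{points}. A point is \emph{inner} if it lies in no first or last strip. A \emph{block} is a product $R\times R'$ of an interval of rows and an interval of columns such that every non-zero entry with its row in $R$ or its column in $R'$ lies in $R\times R'$.

\begin{observation}\label{obs:block}
Either a block contains all inner points, or the points it contains lie in two consecutive row strips and in two consecutive column strips.
\end{observation}

\begin{proof}
Suppose that $R\times R'$ has points in two row strips that are neither equal nor consecutive. Then $R$ contains a whole row strip, so the block has points in the first and the last column strip. Hence $R'$ contains all other column strips, and the block contains all inner points. The case of columns is symmetric.
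\end{proof}

Let $\Omega_r=\mathbb Z_{2^r}^2$. Order it lexicographically by pairs of binary digits, starting from the least significant pair. Then every residue class modulo $2^i$ is an interval.

\begin{lemma}\label{lem:expander}
For every $\lambda>0$ there are arbitrarily large $C$, each with a constant $t$, such that the following holds for all $r$. There are permutations $g_1,\dots,g_C$ of $\Omega_r$ whose average matrix $A$ is symmetric, positive semidefinite and $t$-grid-free, and has all eigenvalues but one at most $\lambda$. In particular,
\[
A^\ell(x,y)\le |\Omega_r|^{-1}+\lambda^\ell
\qquad\text{and}\qquad
\tr A^\ell\le 1+|\Omega_r|\lambda^\ell .
\]
\end{lemma}

\begin{proof}
Add eight copies of the identity to the maps of Fact~\ref{fact:GG}. The average of these sixteen maps is positive semidefinite, with all eigenvalues but one at most $0.95$. Take all their $k$-fold compositions, for any $k$ with $0.95^k\le\lambda$. The two inequalities follow from the spectral decomposition.

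Each $g_j$ is an affine bijection, so it maps residue classes modulo $2^i$ onto such classes. Thus every class $R$ defines a block $R\times g_j(R)$ in the matrix of $g_j$. Suppose that this matrix has a $7$-grid minor, and take a minimal class whose block contains all $25$ inner points. By Observation~\ref{obs:block}, the block of each of its four subclasses contains at most $4$ points, a contradiction. So each $g_j$ is $7$-grid-free, and we can set $t=Cc_7$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $t\ge2$, and let $B$ be a graph of maximum degree at most $\Delta$ with a $t$-grid-free adjacency matrix. If the matrices of all permutations defining a lift $G$ of $B$ are $t$-grid-free, then $\tww(G)\le h(\Delta c_{2t})$.
\end{lemma}

\begin{proof}
Order $V(B)\times[N]$ lexicographically. By K\H{o}nig's edge-coloring theorem, the adjacency matrix of $B$ is a sum of $\Delta$ matrices with at most one $1$ in each row and column. Accordingly, the adjacency matrix of $G$ is a sum of $\Delta$ matrices $M'$. Each arises from a summand $M$ by replacing every $1$ with a $t$-grid-free permutation matrix, and these permutation matrices are blocks of $M'$. By Facts~\ref{fact:grid} and~\ref{fact:MT}, it suffices to show that $M'$ is $2t$-grid-free.

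Suppose that $M'$ has a $2t$-grid minor. None of these blocks contains all inner points, since $2t-2\ge t$. Keep only the points whose two strips have odd indices. By Observation~\ref{obs:block}, kept points in different row strips lie in different blocks, and hence in different row fibers. The same holds for columns. The corresponding entries of $M$ therefore form a $t$-grid minor, a contradiction.
\end{proof}

\section{Polynomial-Time Approximation Algorithms}

\subsection{Initial Setup and Overview}

Let $G$ be an $n$-vertex graph. A \emph{$(k,q,s)$-grouping} is a partition of $V(G)$ into sets $X_1,\dots,X_{k'}$ with $k'\le k$, such that each $X_i$ has at most $q$ vertices and is split by at most $s$ vertices of $\bigcup_{j>i}X_j$.

\begin{lemma}\label{lem:grouping}
A $(k,q,s)$-grouping yields, in polynomial time, a contraction sequence of width at most $k+q+s$.
\end{lemma}

\begin{proof}
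Contract $X_1$ by adding one vertex at a time to a single growing part, then do the same for $X_2$, and so on. Finish by merging the remaining $k'$ parts arbitrarily, which creates red degree at most $k$.

During the first phase, at most $k$ parts are completed groups or the growing part, and all other parts are singletons. Any two singletons are homogeneous, so these other parts have red degree at most $k$. A completed or growing part inside $X_i$ can additionally be non-homogeneous to at most $q$ singletons of $X_i$ and at most $s$ singletons of later groups.
\end{proof}

We find groupings in two ways, proved in the next two subsections.

\begin{lemma}\label{lem:order}
In polynomial time one can compute a $(2T+1,T,T)$-grouping of $G$ for some $T\le 2^{\bigoh(d)}\sqrt n\log n$, where $d=\max\{1,\tww(G)\}$.
\end{lemma}

\begin{lemma}\label{lem:clusters}
Given integers $1\le d\le T$ with $\otww(G)\le d$, let $k=2dn/T+1$. In polynomial time one can compute a $(k,\,4T/d,\,12T^2/d)$-grouping and a contraction sequence of oriented width at most $3T+k$.
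\end{lemma}

\begin{theorem}\label{thm:one}
There is a polynomial-time algorithm which, given an $n$-vertex graph $G$ with $\tww(G)=d\ge1$ and $\otww(G)=d'$, outputs
\begin{enumerate}
\item a contraction sequence of width $\min\{2^{\bigoh(d)}\sqrt n\log n,\ \bigoh(d'^{1/3}n^{2/3})\}$, and
\item a contraction sequence of oriented width $\bigoh(\sqrt{d'n})$.
\end{enumerate}
In particular, twin-width can be approximated within $\bigoh(n^{2/3})$ and oriented twin-width within $\bigoh(\sqrt n)$.
\end{theorem}

\begin{proof}
Both parameters vanish exactly on the graphs that can be reduced to one vertex by merging twins, and these graphs are handled greedily. Hence $d'\ge1$. Lemmas~\ref{lem:grouping} and~\ref{lem:order} give the first bound in item~1. Lemma~\ref{lem:clusters} with $T=\lceil(d'^2n)^{1/3}\rceil$, followed by Lemma~\ref{lem:grouping}, gives the second. Lemma~\ref{lem:clusters} with $T=\lceil\sqrt{d'n}\,\rceil$ gives item~2. Since $d'$ is unknown, we try all values in $[n]$, discard failed runs, and keep the best sequences.
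\end{proof}

\subsection{Proof of Lemma~\ref{lem:order}}

Let $c=(d+2)2^{d+1}$, and equip $V(G)$ with the distance $|N(u)\triangle N(v)|$. We claim that among any $k\ge2$ vertices there are two at distance $\bigoh(cn\log n/k)$. This is trivial for $k\le2c$. Otherwise, let $\rho$ be their minimum distance, and sample $a=\lfloor(k-1)/c\rfloor\ge k/(4c)$ vertices of $G$ uniformly and independently. By Fact~\ref{fact:traces}, two of the $k$ vertices always have the same neighbors in the sample. A union bound gives $k^2e^{-\rho a/n}\ge1$, which proves the claim.

Repeatedly joining a closest pair and discarding one of its vertices thus produces a spanning tree of weight $\bigoh(cn\log^2n)$. The algorithm computes a minimum spanning tree and lists its vertices in preorder. By the triangle inequality, the distances between consecutive vertices sum to some $W=\bigoh(cn\log^2n)$.

Let the weight of an interval of this order be its number of vertices plus the sum of the distances between its consecutive vertices. Set $T=\lceil\sqrt{W+n}\,\rceil$, and greedily cut the order into maximal intervals of weight at most $T$. The union of two consecutive intervals has weight above $T$, so there are at most $2T+1$ intervals. A vertex that splits an interval also splits two consecutive vertices in it, so at most $T$ vertices do. \qed

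\subsection{Proof of Lemma~\ref{lem:clusters}}

We maintain a partition into \emph{clusters}, each either \emph{active} or \emph{retired}. Every cluster has a representative vertex and a \emph{load}, and some pairs of clusters are \emph{linked}. Initially the clusters are active singletons of load $0$, with no links. While at least two clusters are active, we perform the following step.
\begin{enumerate}
\item Find two active representatives $u,v$ such that at most $d$ other active representatives split $\{u,v\}$. Such a pair exists: the active representatives induce a graph of oriented twin-width at most $d$, and the first contraction of an optimal sequence for it qualifies.
\item Merge the clusters of $u$ and $v$. The new cluster has representative $u$, inherits all links, and has the sum of the two loads plus $d$ as its load.
\item Link the new cluster to each other active cluster whose representative splits $\{u,v\}$, and raise the load of each such cluster by $1$.
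\item Retire all active clusters of load at least $T$.
\end{enumerate}
At the end we retire the last active cluster, if there is one.

Two active clusters that are not linked are homogeneous. Indeed, if an active cluster $Y$ is not linked to the newly merged cluster, then by induction it is homogeneous to both merged clusters. Its representative does not split $\{u,v\}$, so $Y$ is homogeneous to their union.

Loads never exceed $2T+d\le3T$, and a cluster has no more links than its load. A cluster with $q$ vertices has load at least $d(q-1)$, so $q\le 4T/d$. The total load grows by at most $2d$ per step, so at most $k$ clusters are ever retired.

An active cluster therefore has out-degree at most $3T+k$, including at the moment it retires. Its out-degree cannot increase afterwards, because the set of vertices splitting it stays the same. Merging the retired clusters arbitrarily completes the required sequence.

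Finally, order the clusters by retirement, breaking ties arbitrarily. When $X$ retires, the vertices of all later clusters belong to active clusters. Those that split $X$ lie in at most $3T$ clusters linked to $X$, each of size at most $4T/d$. This gives the required grouping. \qed

\section{A Matching Low-Degree Lower Bound}

\subsection{Setting Up the Framework}

The construction needs a base graph and a shuffle. We state their properties now and prove them in Subsection~\ref{sub:tools}.

\begin{lemma}\label{lem:base}
For every integer $a\ge1$ there are integers $\Delta,t$ and reals $\alpha,\gamma\in(0,1)$ such that the following holds for every sufficiently large power $b$ of $4$. There is a simple $b$-vertex graph $B$ with at least $ab$ edges, maximum degree at most $\Delta$ and a $t$-grid-free adjacency matrix, in which every set $F$ of edges with $1\le|F|\le b^\alpha$ satisfies
\[
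\beta(F)<|F|/L,\qquad\text{where } L=\gamma\log b .
\]
\end{lemma}

For a distribution $\mu$ on $S_N$, let $\mu^{*\ell}$ be the distribution of a product of $\ell$ independent samples.

\begin{lemma}\label{lem:shuffle}
For every $\lambda\in(0,1)$ there is $t$ such that, for every power $N$ of $4$, some distribution $\mu$ on $S_N$ has the following properties.
\begin{enumerate}
\item It is symmetric: $\mu(\tau)=\mu(\tau^{-1})$ for all $\tau$.
\item With probability at least $1-N^{-2}$, the matrix of $\tau\sim\mu$ is $t$-grid-free.
\item If $N^5\lambda^\ell\le1$, then $|N!\,\mu^{*\ell}(\tau)-1|\le2N^5\lambda^\ell$ for all $\tau\in S_N$.
\end{enumerate}
Moreover, $\mu$ can be sampled in expected time polynomial in $N$.
\end{lemma}

Fix $\varepsilon>0$ and an integer $K\ge3$ with $3/(2K+2)<\varepsilon$. Apply Lemma~\ref{lem:base} with $a=8(K+1)$ to obtain $\Delta,\alpha,\gamma$ and, for every large power $b$ of $4$, a graph $B$. Set
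\[
N=b^K,\qquad n=bN=b^{K+1},\qquad D=\lfloor b^\alpha\rfloor .
\]
Define constants $\theta,\lambda\in(0,1)$ by
\[
3\Delta^2\sqrt\theta=2^{-3/\gamma},\qquad \lambda=\theta\cdot2^{-36K/\gamma},
\]
and let $\mu$ be given by Lemma~\ref{lem:shuffle} for $\lambda$ and $N$. No constant depends on $b$, and all asymptotics refer to $b\to\infty$. We consider two distributions of $N$-lifts of $B$.
\begin{itemize}
\item In the \emph{null distribution} $\QQ$, the permutations $\pi_e$ are uniform and independent.
\item In the \emph{planted distribution} $\PP$, we draw a uniform $g_v\in S_N$ for every vertex $v$ of $B$ and $\tau_e\sim\mu$ for every edge $e=uv$, all independently. We then set $\pi_e=g_v\tau_eg_u^{-1}$.
\end{itemize}
Given $B$, both can be sampled in expected polynomial time. The next two lemmas are proved in Subsections~\ref{sub:null} and~\ref{sub:moments}.

\begin{lemma}\label{lem:null}
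With probability at least $1-n^{-n}$, a graph $G\sim\QQ$ satisfies $\otww(G)\ge b^{K/2-1}-\Delta$.
\end{lemma}

\begin{lemma}\label{lem:moments}
There is a function $\Psi$ on the $N$-lifts of $B$ with $|\Psi|\le4/b^2$ everywhere, such that every test $f$ of degree $D$ satisfies
\[
\E_\PP f=\E_\QQ[f\cdot(1+\Psi)] .
\]
\end{lemma}

Together they yield our main theorem.

\begin{theorem}\label{thm:two}
For every $\varepsilon>0$ there are $d,\delta>0$ such that the distributions $\PP$ and $\QQ$ consist of $n$-vertex graphs of maximum degree at most $d$ and have the following properties.
\begin{enumerate}
\item With probability $1-o(1)$, a graph $G\sim\PP$ has $\tww(G)\le d$.
\item With probability $1-o(1)$, a graph $G\sim\QQ$ has $\tww(G)\ge\otww(G)\ge n^{1/2-\varepsilon}$.
\item Every test $f$ of degree $n^\delta$ satisfies
\[
|\E_\PP f-\E_\QQ f|\le o(1)\cdot\E_\QQ|f-\E_\QQ f|\le o(1)\cdot\sqrt{\operatorname{Var}_\QQ f}.
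\]
\item Some distribution $\PP^*$ at total variation distance $o(1)$ from $\PP$ satisfies $\E_{\PP^*}f=\E_\QQ f$ for all such tests. In other words, under $\PP^*$ any $\lfloor n^\delta\rfloor$ of the permutations $\pi_e$ are uniform and independent.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $(v,i)\mapsto(v,g_v(i))$ is an isomorphism from the lift given by the $\tau_e$ to the lift given by the $\pi_e$. As $B$ has at most $\Delta N$ edges, with probability at least $1-\Delta/N$ all the $\tau_e$ are $t$-grid-free for a constant $t$. Item~1 now follows from Lemma~\ref{lem:lift}, and we may take $d\ge\Delta$. Item~2 follows from Lemma~\ref{lem:null}, since $b^{K/2-1}=n^{1/2-3/(2K+2)}$.

Set $\delta=\alpha/(K+1)$, so that $\lfloor n^\delta\rfloor=D$, and set $\eta=4/b^2$. Lemma~\ref{lem:moments} with $f=1$ shows that $\E_\QQ\Psi=0$. Hence
\[
\E_\PP f-\E_\QQ f=\E_\QQ[(f-\E_\QQ f)\Psi],
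\]
which gives item~3. For item~4, define
\[
\PP^*=\frac{\PP+(\eta-\Psi)\,\QQ}{1+\eta}.
\]
This is a probability distribution, because $\eta-\Psi\ge0$ and $\E_\QQ\Psi=0$. It dominates $\PP/(1+\eta)$, so its distance from $\PP$ is at most $\eta$. By Lemma~\ref{lem:moments}, every test of degree $D$ satisfies $(1+\eta)\E_{\PP^*}f=(1+\eta)\E_\QQ f$.
\end{proof}

Main Result~\ref{res:two} is the case of $\PP^*$ and $\QQ$. The following hypothesis is what the low-degree heuristic predicts from Theorem~\ref{thm:two}. It is used only in Corollary~\ref{cor:hard}.

\begin{hypothesis}\label{hyp}
For every $\varepsilon>0$, no polynomial-time algorithm accepts $G\sim\PP$ with probability $1-o(1)$ and $G\sim\QQ$ with probability $o(1)$.
\end{hypothesis}

\begin{corollary}\label{cor:hard}
Assume Hypothesis~\ref{hyp}, and let $\varepsilon>0$ and a function $f$ be arbitrary. No algorithm computes, for every $n$-vertex graph of twin-width at most $d$, a contraction sequence of width (or of oriented width) at most $f(d)\cdot n^{1/2-\varepsilon}$ in time $f(d)\cdot n^{f(d)}$. This holds even on graphs of bounded degree.
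\end{corollary}

\begin{proof}
Take the distributions and the constant $d$ of Theorem~\ref{thm:two} for $\varepsilon/2$. Run the algorithm for $f(d)\cdot n^{f(d)}$ steps, and accept if it outputs a sequence of oriented width below $n^{1/2-\varepsilon/2}$. By items~1 and~2, this contradicts the hypothesis.
\end{proof}

\subsection{Towards Theorem~\ref{thm:two}: The Base Graph and the Shuffle}\label{sub:tools}

The base graph is a sparse random subgraph of a strong expander, from which we remove all small subgraphs that are too dense.

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Set $c=8a$, $\lambda_0=(4c)^{-16}$, $\gamma=1/(2\log(1/\lambda_0))$ and $\alpha=\gamma/10$. Then $\lambda_0^{-L}=\sqrt b$ and $b^{10\alpha}=2^L$.

Apply Lemma~\ref{lem:expander} with $\lambda_0$ and some $C\ge4a$ to the set $\Omega_r$ of size $b$. Let $H$ be the multigraph with an edge joining $x$ and $g_j(x)$ for every $x\in\Omega_r$ and $j\in[C]$. It is $2C$-regular and has $(2C)^\ell A^\ell(x,y)$ walks of length $\ell$ from $x$ to $y$. Keep each edge independently with probability $p=4a/C$. Note that $2Cp=c$, and that $4ab$ edges are kept in expectation.

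Call a set $F$ of edges \emph{bad} if $1\le|F|\le b^\alpha$ and $\beta(F)\ge|F|/L$. We will show that, in expectation, at most $b$ inclusion-minimal bad sets are kept. Deleting one edge from each of them then leaves, for some outcome, a graph $B$ with at least $ab$ edges and no bad set. It is simple, because loops and pairs of parallel edges are bad. Its maximum degree is at most $2C$, and its adjacency matrix is supported within that of the $t$-grid-free matrix $A$.

Let $F$ be a minimal bad set, and write $\beta=\beta(F)$. Size and cycle rank are additive over components, and deleting a bridge preserves the cycle rank. So $F$ is connected and has no bridge.

If $\beta=1$, then $F$ is a cycle of length at most $L$. The expected number of such cycles kept is at most
\[
\sum_{1\le\ell\le L}c^\ell\tr A^\ell\le Lc^L+b\sum_{\ell\ge1}(c\lambda_0)^\ell\le L\sqrt b+b/3 .
\]

Now let $\beta\ge2$. Since $F$ is bad, but is no longer bad after deleting one edge,
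\[
\beta L/2\le(\beta-1)L<|F|\le\beta L .
\]
Call a thread \emph{short} if it has fewer than $L/12$ edges, and \emph{long} otherwise. The short threads have fewer than $\beta L/4$ edges in total. They thus form a proper subset of $F$, whose cycle rank is below $\beta/4$ by minimality.

View the threads as the edges of a multigraph on their ends. Extend a spanning forest of the short threads to a spanning tree of this multigraph. Exactly $\beta$ threads lie outside the tree, and at least $3\beta/4$ of them are long.

The \emph{shape} of $F$ is this multigraph together with the lengths of the threads. We bound the expected number of kept copies of a fixed shape by counting systems of walks in $H$. There are $b$ images for the root of the tree. The threads of the tree and the other short threads each contribute at most $(2C)^\ell$ choices, where $\ell$ is the length of the thread. A long thread outside the tree has both ends already placed, so it contributes at most
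\[
(2C)^\ell(b^{-1}+\lambda_0^\ell)\le(2C)^\ell\cdot2\lambda_0^{L/12}
\]
choices. As $2\lambda_0^{L/12}\le1$ for large $b$, the expected number of copies is at most
\[
b\,c^{|F|}\bigl(2\lambda_0^{L/12}\bigr)^{3\beta/4}
\le b\,2^\beta\bigl(c\lambda_0^{1/16}\bigr)^{\beta L}
=b\,2^\beta4^{-\beta L}.
\]

A shape is described by at most $3\beta$ threads, each with two ends among $2\beta$ labels and a length of at most $b^\alpha$. Since $\beta\le b^\alpha$, there are at most $(2b^\alpha)^{9\beta}$ shapes of cycle rank $\beta$. For large $b$ we have $2(2b^\alpha)^9\le2^L$. The total contribution of all $\beta\ge2$ is therefore at most $b\sum_{\beta\ge2}2^{-\beta L}=o(b)$. Together with the cycles, this is at most $b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shuffle}]
Apply Lemma~\ref{lem:expander} with $\lambda$ to the set $\Omega=\Omega_r$ of size $N^4$. A \emph{ranking} of $x\in\Omega^N$ is a permutation $\sigma\in S_N$ such that $x_i<x_j$ implies $\sigma(i)<\sigma(j)$.

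Choose $x\in\Omega^N$ uniformly, and choose each $y_i$ independently from the distribution $A(x_i,\cdot)$. Given $x$ and $y$, let $\sigma$ and $\sigma'$ be independent uniform rankings of $x$ and $y$. We define $\mu$ as the distribution of $\tau=\sigma'\sigma^{-1}$. It can be sampled efficiently. It is symmetric because $A$ is symmetric, so that $(x,\sigma)$ and $(y,\sigma')$ are exchangeable.

Both $x$ and $y$ are uniform. So with probability at least $1-N^{-2}$, neither has a repeated entry. In that case the order-preserving maps $\sigma(i)\mapsto x_i$ and $\sigma'(i)\mapsto y_i$ send the non-zero entries of the matrix of $\tau$ to non-zero entries of $A$. This proves item~2.

For item~3, note that permuting the indices by a fixed $\omega\in S_N$ turns $(\sigma,\sigma')$ into $(\sigma\omega,\sigma'\omega)$ without changing its distribution. Hence $\sigma$ is uniform and independent of $\tau$. The transition matrix from $\sigma$ to $\sigma'$ is therefore the symmetric, doubly stochastic matrix $M(\sigma,\sigma')=\mu(\sigma'\sigma^{-1})$.

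Use the inner products given by the uniform distributions on $S_N$ and on $\Omega^N$. For $f\colon S_N\to\mathbb R$, let $(Uf)(x)=\E[f(\sigma)\mid x]$. Then
\[
\|Uf\|\le\|f\|
\qquad\text{and}\qquad
\langle f,Mf\rangle=\E[f(\sigma)f(\sigma')]=\langle Uf,A^{\otimes N}Uf\rangle .
\]
So $M$ is positive semidefinite. Suppose that its $i$-th largest eigenvalue is $m>0$. Then $U$ is injective on the span of the first $i$ eigenvectors, and the Rayleigh quotient of $A^{\otimes N}$ on the image is at least $m$. By the Courant--Fischer theorem, the $i$-th largest eigenvalue of $A^{\otimes N}$ is at least $m$. Consequently,
\[
\tr M^\ell\le(\tr A^\ell)^N\le(1+N^4\lambda^\ell)^N\le1+2N^5\lambda^\ell
\]
whenever $N^5\lambda^\ell\le1$.

Subtracting $1/N!$ from every entry of $M^\ell$ removes one eigenvalue $1$ and leaves a positive semidefinite matrix. All its diagonal entries equal $(\tr M^\ell-1)/N!$, so this number bounds the absolute value of every entry. The entries are the values $\mu^{*\ell}(\tau)-1/N!$, which proves item~3.
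\end{proof}

\subsection{The Proof of Lemma~\ref{lem:null}}\label{sub:null}

Let $s=b^{K/2-1}$, and let $G$ be a lift with a contraction sequence of oriented width at most $s-\Delta-1$. We first show that $E(G)$ is contained in a small set of pairs with a short description.

At any time, a part $X$ has edges to at most $s-1$ other parts. Indeed, suppose that a part has an edge to $X$ and contains no vertex splitting $X$. Then one of its vertices is adjacent to all of $X$, and there are at most $\Delta$ such vertices.

Follow the sequence, with all vertices initially \emph{free}. Whenever a part contains at least $s$ free vertices, declare them a new \emph{group}, after which they are no longer free. Any vertices still free at the end form a last group. Each group has fewer than $2s$ vertices, and the number $k$ of groups satisfies $ks\le n+s\le2n$.

Free vertices that share a part always end up in the same group. Hence every group has edges to at most $s-1$ later groups. For each group, write a list of $s$ groups (with repetitions allowed) that contains these and the group itself. Let $Z$ be the set of vertex pairs that join a group to a group on its list. Then
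\[
E(G)\subseteq Z\qquad\text{and}\qquad |Z|\le ks(2s)^2\le8ns^2 .
\]
The set $Z$ is determined by the assignment of vertices to groups and by the lists. So it belongs to a family of at most $n^n\cdot n^{2n}=n^{3n}$ sets that does not depend on $G$.

Fix a set $Z$ of this family and an edge $uv$ of $B$. Let $z_i$ be the number of pairs in $Z$ between $(u,i)$ and the fiber of $v$. By the inequality of arithmetic and geometric means, a uniform perfect matching between the two fibers lies in $Z$ with probability at most
\[
\frac{\prod_iz_i}{N!}\le\Bigl(\frac{e|Z|}{N^2}\Bigr)^N\le\Bigl(\frac{8e}{b}\Bigr)^N\le b^{-N/2}.
\]
Under $\QQ$ there are at least $ab$ independent matchings. Thus $E(G)\subseteq Z$ holds with probability at most $b^{-an/2}=n^{-4n}$. A union bound over the family completes the proof. \qed

\subsection{The Proof of Lemma~\ref{lem:moments}}\label{sub:moments}

Let $\kappa=N!\,\mu$. For an edge $e=uv$ of $B$, write $\kappa_e=\kappa(g_v^{-1}\pi_eg_u)$. For $F\subseteq E(B)$, define two functions of the lift by averaging over independent uniform $g_v\in S_N$:
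\[
\Lambda_F=\E_g\prod_{e\in F}\kappa_e,
\qquad
\Psi_F=\E_g\prod_{e\in F}(\kappa_e-1).
\]
The density of $\PP$ with respect to $\QQ$ is $\Lambda_{E(B)}=\sum_{F\subseteq E(B)}\Psi_F$, and $\Psi_\emptyset=1$. For $e\in F$, the average of $\Psi_F$ over $\pi_e$ is zero. So if $f$ depends only on the permutations of the edges in a set $S$, then $\E_\QQ[f\Psi_F]=0$ unless $F\subseteq S$. By linearity, the identity in the lemma holds for
\[
\Psi=\sum_{1\le|F|\le D}\Psi_F .
\]
It remains to show that $|\Psi|\le4/b^2$. We fix an arbitrary lift and use two ways of averaging out vertices.

First, suppose that a vertex $v$ has degree $1$ in $F$, with incident edge $e$. Averaging over $g_v$ replaces $\kappa_e$ by $1$. Hence $\Lambda_F=\Lambda_{F\setminus\{e\}}$ and $\Psi_F=0$.

Second, consider a thread $u_0,\dots,u_\ell$ of a leafless set $F$. Since $\mu$ is symmetric, reversing an edge and inverting its permutation does not change $\kappa_e$. We may thus assume that $e_i$ points from $u_{i-1}$ to $u_i$. Let $h_i=g_{u_i}^{-1}\pi_{e_i}g_{u_{i-1}}$. Given $g_{u_0}$ and $g_{u_\ell}$, the tuple $(h_1,\dots,h_\ell)$ is uniform among all tuples whose product $h_\ell\cdots h_1$ equals
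\[
h=g_{u_\ell}^{-1}\pi_{e_\ell}\cdots\pi_{e_1}g_{u_0}.
\]
Averaging over the internal vertices therefore replaces
\[
\prod_i\kappa_{e_i}\ \text{ by }\ N!\,\mu^{*\ell}(h),
\qquad\text{and}\qquad
\prod_i(\kappa_{e_i}-1)\ \text{ by }\ N!\,\mu^{*\ell}(h)-1 .
\]

In this subsection a thread is \emph{long} if $\ell\ge L/6$. For a long thread we have $2N^5\le b^{6K}=2^{6KL/\gamma}\le2^{36K\ell/\gamma}$. Lemma~\ref{lem:shuffle} and the choice of $\lambda$ then give
\begin{equation}\label{eq:thread}
|N!\,\mu^{*\ell}(h)-1|\le\theta^\ell .
\end{equation}
By Lemma~\ref{lem:base}, a non-empty leafless set $F$ with $|F|\le D$ has fewer than $3|F|/L$ threads. Its long threads thus contain more than half of its edges.

We claim that $\Lambda_F\le2^{|F|}$ whenever $|F|\le D$. This follows by induction on $|F|$. If $F$ has a vertex of degree $1$, remove its edge. Otherwise remove a long thread, which by~\eqref{eq:thread} contributes a factor of at most $2$, while all other factors are non-negative.

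Now let $F$ be non-empty and leafless with $|F|\le D$, and let $F'$ consist of its edges outside long threads. Average out the internal vertices of all long threads, and bound $|\kappa_e-1|$ by $\kappa_e+1$ on $F'$. Using~\eqref{eq:thread} and the claim, we obtain
\[
|\Psi_F|\le\theta^{|F|/2}\,\E_g\prod_{e\in F'}(\kappa_e+1)
=\theta^{|F|/2}\sum_{S\subseteq F'}\Lambda_S
\le(3\sqrt\theta)^{|F|}.
\]

Every component of $F$ has cycle rank at least $1$, and hence more than $L$ edges by Lemma~\ref{lem:base}. The graph $B$ has at most $b\Delta^{2m}$ connected sets of $m$ edges, because each is traced by a closed walk of length $2m$. Summing over the possible collections of components yields
\[
|\Psi|\le\exp\Bigl(\sum_{m>L}b\,(3\Delta^2\sqrt\theta)^m\Bigr)-1
\le\exp\bigl(2b\cdot2^{-3L/\gamma}\bigr)-1
=e^{2/b^2}-1\le\frac4{b^2}.
\]
This proves Lemma~\ref{lem:moments}, and with it Theorem~\ref{thm:two}. \qed

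\end{document}
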